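\documentclass[10pt,twoside,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\gen[1]{\langle #1\rangle}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Max{Max}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\lv{lv}

\begin{document}
\title{Noetherian spectra have no Borel characterization\\
Kaplansky's problem in Krull dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaplansky asked for a characterization of the ordered sets that are prime spectra of commutative Noetherian rings. We prove that the countable two-dimensional ones form a complete analytic set. Hence no countable list of conditions on elements, finite subsets and chains characterizes them. The rings we use are localizations of one smooth affine surface, so the conclusion also holds for regular or excellent domains. In the opposite direction, we characterize the countable spectra of two-dimensional Noetherian domains in which each nonzero prime lies in finitely many maximal ideals. The upper bound on the complexity uses Coquand and Lombardi's characterization of Krull dimension by algebraic identities.
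\end{abstract}

\noindent MSC 2020: 13E05, 13C15, 03E15, 06A06, 13C20

\medskip\noindent Key words: Noetherian ring, Prime spectrum, Kaplansky's problem, Krull dimension, Analytic set.

\vspace{2em}\centerline{\bf Notice}

\medskip
Rings are commutative and orders are partial. The proofs are in classical mathematics. Kaplansky's problem asks for a characterization, so a negative answer has to say which characterizations it excludes. This is explained in the introduction and made precise in the annex.

\tableofcontents

\section*{Introduction}

Which ordered sets are isomorphic to $(\Spec R,\subseteq)$ for a Noetherian ring $R$? We call them \emph{Noetherian spectra}. The question is attributed to Kaplansky, around 1950, and it has remained open even for domains of dimension two. We refer to the survey \cite[Wiegand, Wiegand]{WW} for its history.

Without the Noetherian hypothesis, spectra are described in \cite[Hochster]{Ho}. With it, there are three kinds of results. Necessary conditions come from the principal ideal theorem, as in \cite[McAdam]{Mc}. Embedding theorems place any finite ordered set inside a Noetherian spectrum with saturated chains preserved \cite{He,DL,CoL}. Finally, certain spectra have been characterized by axioms: that of $\Z[t]$ in \cite[Wiegand]{Wi}, and that of a polynomial ring over a countable semilocal one-dimensional Noetherian domain in \cite[Heinzer, Wiegand]{HW}.

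These conditions and axioms speak of elements, finite subsets and integers, or of all chains. The countable orders satisfying such conditions form a Borel set, or at worst a coanalytic set. We show that no list of this kind can be complete.

\begin{quote}\em
The two-dimensional Noetherian spectra form a complete analytic subset of the space of orders on $\N$. Every coanalytic condition satisfied by all of them is also satisfied by a two-dimensional order that is not a Noetherian spectrum.
\end{quote}

All our examples have a least element. For such orders, dimension two is the first possible one: in dimension at most one, a countable order with a least element is the spectrum of a localization of $\Z$.

We take a characterization of Krull dimension, and some terminology, from \cite[Coquand, Lombardi]{CL}. There a prime ideal is approached through a partial specification $(J,U)$, which lists elements that it must contain and elements that it must avoid. When a specification cannot be met, an algebraic identity certifies it. The identities that express Krull dimension give our upper bound on the complexity.

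\medskip\noindent The paper is arranged as follows.

\paragraph{Noetherian rings and algebraic identities}~

\noindent In Section \ref{secId} we recall what we need from \cite{CL} and deduce that the countable Noetherian spectra of a given finite dimension form an analytic set.

\paragraph{The surface of a tree}~

\noindent In Section \ref{secTree} we attach to each tree $T$ an explicit two-dimensional ordered set $X_T$.

\paragraph{Well-founded trees}~

\noindent In Section \ref{secWF} we show that $X_T$ is not a Noetherian spectrum when $T$ has no infinite branch.

\paragraph{Trees with a branch}~

\noindent In Section \ref{secBranch} we realize $X_T$ when $T$ has an infinite branch. Matching two countable spectra step by step is the method of \cite{Wi}. Adjusting a class group by deleting primes goes back to \cite[Claborn]{Cb}, and for elliptic curves to \cite[Rosen]{Ro}. Our ground field is of the kind used in \cite[Clark]{Ck}.

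\paragraph{Kaplansky's problem}~

\noindent Section \ref{secKap} contains the main theorem (Theorem \ref{thMain}) and a positive counterpart (Theorem \ref{thPos} and Corollary \ref{corPos}).

\paragraph{Annex}~

\noindent The annex collects the descriptive set theory that we use.

\paragraph{Conclusion}~

\noindent Any criterion for Noetherian spectra must, like the definition itself, go beyond coanalytic conditions, for instance by asserting the existence of an infinite auxiliary object. We do not exclude criteria of that form, and we do not treat the problem restricted to local rings.

Complete analyticity has been used in this way to close other classification problems, for instance in \cite[Foreman, Rudolph, Weiss]{FRW}. The closest results we know for spectra are the non-axiomatizability theorems for real spectra \cite[Mellor, Tressl]{MT} and for spectra of lattice-ordered groups \cite[Wehrung]{We}, which rest on uncountable examples. We know of no earlier result of this type for Noetherian spectra.

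\section{Noetherian rings and algebraic identities}\label{secId}

\subsection{Idealistic primes and singular sequences}

\begin{definition} Let $R$ be a ring.
\begin{itemize}
\item An \emph{idealistic prime} is a pair $(J,U)$ of subsets of $R$. It \emph{collapses} if the ideal $\gen J$ meets the multiplicative monoid generated by $U$.
\item A sequence $(x_0,\dots,x_d)$ in $R$ is \emph{singular} if there are $a_i\in R$ and $e_i\in\N$ with
$$x_0^{e_0}\bigl(\cdots\bigl(x_d^{e_d}(1+a_dx_d)+\cdots\bigr)+a_0x_0\bigr)=0 .$$
\end{itemize}
\end{definition}

\begin{theorem}[{\cite[Sections 1.1 and 1.4]{CL}}]\label{thCL}~
\begin{enumerate}
\item The pair $(J,U)$ collapses if and only if no prime ideal contains $J$ and avoids $U$.
\item We have $\dim R\le d$ if and only if every sequence of $d+1$ elements is singular.
\end{enumerate}
\end{theorem}

\subsection{Noetherianity in finite dimension}

The ascending chain condition quantifies over infinite sequences. In finite dimension, finite lists are enough.

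\begin{proposition}\label{propNoeth}
A ring $R$ is Noetherian of dimension $\le d$ if and only if it satisfies the following two conditions.
\begin{enumerate}
\item Every sequence of $d+1$ elements is singular.
\item Every finitely generated proper ideal $J$ contains a finite product of finitely generated primes, each of which contains $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thCL}, condition 1 says that $\dim R\le d$. Condition 2 is classical for Noetherian rings. Conversely, assume both, and suppose that a prime $P$ is not finitely generated. Condition 2 for $J=0$ gives a finitely generated prime $P_0\subseteq P$. Given a finitely generated prime $P_i\subseteq P$, choose $x\in P\setminus P_i$. Condition 2 for $P_i+\gen x$ gives a finitely generated prime $P_{i+1}$ with $P_i\subsetneq P_{i+1}\subseteq P$. This contradicts $\dim R\le d$. So all primes are finitely generated, and $R$ is Noetherian by Cohen's theorem.
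\end{proof}

\begin{lemma}\label{lemCount}
A countable Noetherian spectrum is the spectrum of a countable Noetherian ring.
\end{lemma}

\begin{proof}
Let $R$ be Noetherian with countable spectrum. Take a countable elementary subring $R_0$ containing a finite generating set of each prime. For a finitely generated ideal $J$ of $R_0$, elementarity shows that $JR\cap R_0=J$, and that $J$ is prime exactly when $JR$ is prime. Hence $R_0$ is Noetherian, and $J\mapsto JR$ is an order embedding $\Spec R_0\to\Spec R$. It is onto by the choice of $R_0$.
\end{proof}

We write $\mathcal N_d$ for the set of orders on $\N$ that are Noetherian spectra of dimension $d$.

\begin{corollary}\label{corAn}
The set $\mathcal N_d$ is analytic.
\end{corollary}

\begin{proof}
Consider the triples formed by an order on $\N$, a ring structure on $\N$ and a sequence $(J_x)_{x\in\N}$ of finite subsets of this ring. Require that the order have dimension $d$, that the ring satisfy the two conditions of Proposition \ref{propNoeth}, and that $x\mapsto\gen{J_x}$ be an order isomorphism onto the set of finitely generated primes. All quantifiers here range over integers and finite lists, so these triples form a Borel set. By Lemma \ref{lemCount} its projection is $\mathcal N_d$.
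\end{proof}

\section{The surface of a tree}\label{secTree}

\subsection{Weights}

A \emph{tree} is a nonempty set of finite sequences of natural numbers, closed under initial segments. A \emph{branch} is an infinite sequence all of whose finite initial segments are in the tree. A tree without branches is \emph{well-founded}. It then has an ordinal-valued rank function, which strictly decreases when a sequence is extended.

\begin{notations}
A \emph{word} is a finite sequence $\sigma=((s_1,n_1),\dots,(s_r,n_r))$ of pairs of natural numbers. We put $s(\sigma)=(s_1,\dots,s_r)$. If $r\ge1$, we put $n(\sigma)=n_r$ and write $\sigma^-$ for $\sigma$ with its last pair removed. For the empty word, $n(\emptyset)=-1$.
\begin{itemize}
\item $V$ is the $\Q$-vector space with a basis $(e_\sigma)$ indexed by all words.
\item $\deg:V\to\Q$ is the linear form with $\deg e_\sigma=1$ for all $\sigma$.
\item For $n\in\N$, the linear map $\rho_n:V\to V$ is given by
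$$\rho_ne_\sigma=\begin{cases}0&\text{if }n<n(\sigma),\\ e_{\sigma^-}&\text{if }n=n(\sigma),\\ e_\sigma&\text{if }n>n(\sigma).\end{cases}$$
\item For a tree $T$, the subspace $V_T$ is spanned by the $e_\sigma$ with $s(\sigma)\in T$.
\item For a branch $b$ of $T$, the subspace $V_b\subseteq V_T$ is spanned by the $e_\sigma$ such that $s(\sigma)$ is an initial segment of $b$.
\end{itemize}
\end{notations}

The maps $\rho_n$ preserve $V_T$ and $V_b$. For a given $v$ we have $\rho_nv=v$ for all large $n$.

If $T$ is well-founded, the \emph{rank} of $e_\sigma\in V_T$ is the rank of $s(\sigma)$. The \emph{level} $\lv(v)$ of a nonzero $v\in V_T$ is the least rank of a basis vector occurring in $v$.

\begin{lemma}[Descent]\label{lemDesc}
Let $T$ be well-founded and $v\in V_T$. If $\rho_nv\ne0$ and $\rho_{n+1}v=0$, then $\lv(v)<\lv(\rho_nv)$.
\end{lemma}

\begin{proof}
Write $v=\sum c_\sigma e_\sigma$ and $\alpha=\lv(v)$. The rank of $e_{\sigma^-}$ exceeds that of $e_\sigma$. So, modulo the basis vectors of rank $>\alpha$, the vector $\rho_jv$ is the sum of the $c_\sigma e_\sigma$ of rank $\alpha$ with $n(\sigma)<j$. This sum vanishes for $j=n+1$, hence also for $j=n$. Thus only basis vectors of rank $>\alpha$ occur in $\rho_nv$.
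\end{proof}

\begin{lemma}[Density]\label{lemDens}
Let $b=(b_1,b_2,\dots)$ be a branch, $v_0,\dots,v_{N-1}\in V_b$ and $\delta\in\Q$. There is $\gamma\in V_b$ with $\deg\gamma=\delta$ and $\rho_n\gamma=v_n$ for all $n<N$.
\end{lemma}

\begin{proof}
Let $\tau_n:V_b\to V_b$ be the linear map that sends $e_\sigma$, for $\sigma$ of length $r$, to the basis vector indexed by $\sigma$ followed by $(b_{r+1},n)$. Then $\rho_n\tau_n$ is the identity and $\rho_j\tau_n=0$ for $j<n$. Put $\gamma_0=0$ and $\gamma_{n+1}=\gamma_n+\tau_n(v_n-\rho_n\gamma_n)$. By induction $\rho_j\gamma_n=v_j$ for $j<n$. Take $\gamma=\gamma_N+(\delta-\deg\gamma_N)\,\tau_Ne_\emptyset$.
\end{proof}

\subsection{Points and curves}

\begin{definition}
A \emph{surface} is a countable ordered set of dimension two, with a least element $0$, in which two distinct elements of height one have finitely many common upper bounds. Elements of height one are \emph{curves} and elements of height two are \emph{points}. A point $m$ \emph{lies on} a curve $q$ if $q<m$.
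\end{definition}

\begin{definition}\label{defX}
The ordered set $X$ consists of a least element $0$ and of the following points and curves.
\begin{enumerate}
\item The points are the triples $m=(n,v,j)\in\N\times V\times\N$. The \emph{weight} of $m$ is $w(m)=\rho_nv$.
\item For each $n$ there is a \emph{special curve} $\ell_n$. Its points are those with first coordinate $n$. A \emph{divisor on $\ell_n$} is a finite formal sum, possibly zero, of these points with coefficients in $\N$. We extend $w$ additively to divisors.
\item The \emph{ordinary curves} are the tuples $q=(v;E_0,\dots,E_{N-1};i)$, where $N,i\in\N$, where $v\in V$ satisfies $\deg v>0$, and where $E_n$ is a divisor on $\ell_n$ with $w(E_n)=\rho_nv$. We call $N$ the \emph{length} of $q$ and $w(q)=v$ its \emph{weight}.
\item Fix an injection $q\mapsto\#q$ from the set of ordinary curves to $\N$, and put
$$q\cdot\ell_n=\begin{cases}E_n&\text{if }n<N,\\ \text{the point }(n,v,\#q)&\text{if }n\ge N.\end{cases}$$
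The points of $q$ are those occurring in one of the divisors $q\cdot\ell_n$.
\end{enumerate}
For a tree $T$, the ordered subset $X_T$ consists of $0$, the $\ell_n$, the points $(n,v,j)$ with $v\in V_T$, and the ordinary curves whose weight is in $V_T$ and whose divisors $E_n$ involve only such points.
\end{definition}

For every ordinary curve $q$ and every $n$ we have
\begin{equation}\label{eqW}
w(q\cdot\ell_n)=\rho_n\,w(q).
\end{equation}
The special curves are pairwise disjoint. Two distinct ordinary curves have no common point on $\ell_n$ once $n$ is at least both lengths. So $X_T$ is a surface. The weights and multiplicities only serve to describe it: the sole structure on $X_T$ is the order.

Fix an enumeration of $X$. Listing the infinite subset $X_T$ in the induced order of enumeration identifies $X_T$ with an order on $\N$.

\begin{lemma}\label{lemCont}
The map $T\mapsto X_T$, from trees to orders on $\N$, is continuous.
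\end{lemma}

\begin{proof}
A given element of $X$ belongs to $X_T$ exactly when a certain finite set of sequences is contained in $T$. So the first $r$ elements of $X_T$ are locally constant in $T$, for each $r$.
\end{proof}

\section{Well-founded trees}\label{secWF}

\begin{theorem}\label{thWF}
If $T$ is well-founded, then $X_T$ is not a Noetherian spectrum.
\end{theorem}

\begin{proof}
Suppose that $x\mapsto P_x$ is an isomorphism $X_T\to\Spec R$ with $R$ Noetherian. After dividing by $P_0$ we may assume that $R$ is a domain. For $h\ne0$, let $C(h)$ be the finite set of ordinary curves $q$ with $h\in P_q$. We have the following fact.
\begin{itemize}
\item[$(*)$] If $h\notin P_{\ell_n}$ and $m$ is a point of $\ell_n$, then $h\in P_m$ if and only if $m$ lies on a curve of $C(h)$.
\end{itemize}
Indeed, if $h\in P_m$, the principal ideal theorem gives a curve $q<m$ with $h\in P_q$. This curve is not $\ell_n$, and $m$ lies on no other special curve. The converse is clear.

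For a nonempty finite set $C$ of ordinary curves, put
$$\Sigma(C)=\Bigl\{\sum\nolimits_{q\in C}r_q\,w(q)\ :\ r_q\in\Z,\ r_q\ge1\Bigr\}.$$
These vectors have positive degree, so they are nonzero. Only finitely many basis vectors occur in them, so their levels have a maximum, which we call $\lv(C)$.

Among the $f\ne0$ with $C(f)\ne\emptyset$, choose one for which $\lv(C(f))$ is least. Take $n$ so large that $f\notin P_{\ell_n}$ and that each $q\in C(f)$ has length $\le n$ and satisfies $\rho_nw(q)=w(q)$. The curves $q\in C(f)$ then meet $\ell_n$ in distinct single points $m_q$, and $w(m_q)=w(q)$.

No prime contains both $P_{\ell_n}$ and $P_{\ell_{n+1}}$. So the idealistic prime $(P_{\ell_n}\cup P_{\ell_{n+1}},\{1\})$ collapses: we have $1=a+a'$ with $a\in P_{\ell_n}$ and $a'\in P_{\ell_{n+1}}$. Put $g=a+a'f$. Then
$$g\equiv f \bmod P_{\ell_n},\qquad g\equiv1\bmod P_{\ell_{n+1}}.$$
By $(*)$, applied to $f$ and to $g$, the points of $\ell_n$ lying on a curve of $C(g)$ are exactly the $m_q$. In particular $C(g)\neq\emptyset$. No curve of $C(g)$ meets $\ell_{n+1}$.

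Let $v=\sum_{p\in C(g)}r_p\,w(p)$ be any element of $\Sigma(C(g))$. The divisor $\sum r_p\,(p\cdot\ell_n)$ has support $\{m_q:q\in C(f)\}$, and the divisor $\sum r_p\,(p\cdot\ell_{n+1})$ is zero. By \eqref{eqW},
$$\rho_nv\in\Sigma(C(f))\qquad\text{and}\qquad\rho_{n+1}v=0 .$$
Lemma \ref{lemDesc} gives $\lv(v)<\lv(\rho_nv)\le\lv(C(f))$. Hence $\lv(C(g))<\lv(C(f))$, which contradicts the choice of $f$.
\end{proof}

\section{Trees with a branch}\label{secBranch}

\subsection{A fixed affine surface}

Let $\mathcal E$ be the elliptic curve $\eta^2=\xi^3+\xi+1$ over $\Q$. Let $k$ be the field generated over $\Q$ by the coordinates of points $(\xi_i,\eta_i)$, $i\in\N$, of $\mathcal E$, where the $\xi_i$ are algebraically independent. These points are $\Z$-linearly independent, since a relation would make one of them algebraic over the others. We put
$$D=k[\xi,\eta]/\gen{\eta^2-\xi^3-\xi-1},\qquad A=D[t].$$
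Then $D$ is a countable Dedekind domain, $k$ is algebraically closed in the fraction field $K$ of $D$, and $\Pic D\simeq\mathcal E(k)$ contains a free abelian group of infinite rank. We write $[\mathfrak a]$ for the class of an ideal $\mathfrak a$.

We use Hilbert's irreducibility theorem in the following form \cite[Theorem 13.4.2]{FJ}. Let $L$ be a finitely generated transcendental extension of a field of characteristic zero. Given finitely many irreducible polynomials in $L(s)[y]$, there are infinitely many values of $s$ in $L$ at which they are all defined and irreducible. This applies to $k$ and its finite extensions, which are finitely generated and transcendental over $\Q(\xi_i,\eta_i:i\ge1)$.

\subsubsection*{Horizontal primes}

A prime $P$ of $A$ is \emph{horizontal} if it has height one and $P\cap k[t]=0$. Every other nonzero prime of $A$ contains an irreducible polynomial of $k[t]$.

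By Gauss's lemma, the primes of height one are of two kinds. There are the $zA$ with $z\in\Max D$, which are horizontal; we put $[zA]=[z]$. There are also the ideals
$$P=fK[t]\cap A=f\mathfrak a^{-1}A,$$
where $f\in A$ is irreducible in $K[t]$ and $\mathfrak a$ is generated by its coefficients; we put $[P]=-[\mathfrak a]$. Such a prime is horizontal unless $f$ is proportional to a polynomial of $k[t]$.

For $P$ horizontal and $c\in k$, let $P(c)$ be the image of $P$ under $t\mapsto c$. It is a nonzero ideal of $D$ of class $[P]$. If $[P]=0$, then $P$ is principal.

Every nonzero ideal $\mathfrak a$ of $D$ can be written
\begin{equation}\label{eqGen}
\mathfrak a=\gen{a,a'}\quad\text{with } a'\ne0 \text{ and } a/a'\notin k .
\end{equation}
Indeed, choose a nonzero $a'\in\mathfrak a$ that does not generate $\mathfrak a$, and complete it to a pair of generators, as one can in any Dedekind domain.

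\begin{lemma}\label{lemHilb}~
\begin{enumerate}
\item If $P_1,\dots,P_r$ are distinct horizontal primes, there are infinitely many $c\in k$ such that $P_1(c),\dots,P_r(c)$ are distinct maximal ideals of $D$.
\item Every class in $\Pic D$ contains infinitely many maximal ideals.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{1.} The ring $(A/P_i)\otimes_{k[t]}k(t)$ is a finite field extension of $k(t)$. Let $F_i(t,y)$ be the minimal polynomial of a primitive element. For a suitable nonzero $h\in k[t]$ we have $(A/P_i)[1/h]\simeq k[t,1/h][y]/\gen{F_i}$ for all $i$. If $h(c)\ne0$ and $F_i(c,y)$ is irreducible, then $D/P_i(c)\simeq k[y]/\gen{F_i(c,y)}$ is a field. This holds for all $i$ for infinitely many $c$. For $i\ne j$, only finitely many maximal ideals of $A$ contain $P_i+P_j$, so $P_i(c)=P_j(c)$ for only finitely many of these $c$.

\emph{2.} Given a class $\kappa$, take $\mathfrak a$ of class $-\kappa$, written as in \eqref{eqGen}. Then $P=(a-a't)\mathfrak a^{-1}A$ is horizontal of class $\kappa$. The ideals $P(c)$ are pairwise comaximal, and infinitely many of them are maximal by item 1.
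\end{proof}

\begin{lemma}[Interpolation]\label{lemInt}
Let $c_0,\dots,c_{N-1}\in k$ be distinct, let $\kappa\in\Pic D$, and let $\mathfrak b_0,\dots,\mathfrak b_{N-1}\subseteq D$ be nonzero ideals of class $\kappa$. There are infinitely many horizontal primes $P$ with $[P]=\kappa$ and $P(c_n)=\mathfrak b_n$ for all $n<N$.
\end{lemma}

\begin{proof}
Take $\mathfrak a$ of class $-\kappa$, written as in \eqref{eqGen}, and write $\mathfrak a\mathfrak b_n=\gen{y_n}$. Lagrange interpolation gives $f_0\in\mathfrak aA$ of degree $<N$ with $f_0(c_n)=y_n$. Put
$$\pi=\prod\nolimits_{n<N}(t-c_n),\qquad f_1=f_0+(at+a't^{N+2})\,\pi .$$
For $s\in\mathfrak a$, the polynomial $f_1+s\pi$ lies in $\mathfrak aA$ and takes the value $y_n$ at $c_n$. Its leading coefficient is $a'$ and its coefficient of $t^{N+1}$ is $a$. So its coefficients generate $\mathfrak a$, and it is not proportional to a polynomial of $k[t]$.

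Choose $z\in\Max D$ containing neither $a'$ nor any $y_n$, and let $L=D/z$. The images of $f_1$ and $\pi$ in $L[t]$ are coprime. Hence, for an indeterminate $s$, the polynomial $f_1+s\pi$ is irreducible in $L(s)[t]$. It stays irreducible for infinitely many values of $s$ in $L$. These values lift to $\mathfrak a$, because $\mathfrak a\not\subseteq z$. For each lift $s$, the polynomial $f_1+s\pi$ is irreducible in $K[t]$, since its leading coefficient is a unit at $z$. The primes $(f_1+s\pi)\mathfrak a^{-1}A$ are distinct and have the required properties.
\end{proof}

\subsection{Partial specifications of an isomorphism}

For the rest of this section, $T$ is a tree with a branch $b$. Points and curves are those of $X_T$, and $\equiv$ denotes congruence in $V_T$ modulo $V_b$.

A free abelian group of infinite rank maps onto the countable group $V_T$. Since $V_T$ is divisible, such a map extends to a surjective homomorphism
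$$\psi:\Pic D\to V_T .$$
Let $\psi_n:\Pic D\to V_T/V_b$ be the map induced by $\rho_n\psi$.

\begin{definition}\label{defSpec}
A \emph{partial specification} consists of:
\begin{itemize}
\item an integer $N$ and distinct elements $c_0,\dots,c_{N-1}$ of $k$;
\item for each $n<N$, an injection $\varphi_n$ from the points of $\ell_n$ to $\Max D$; the complement of its image is denoted by $Z_n$;
\item a finite set $Q$ of ordinary curves of length $\le N$, with a horizontal prime $P_q$ for each $q\in Q$;
\item a finite set $F\subseteq A$ of generators of principal horizontal primes.
\end{itemize}
The primes $P_q$ and $fA$, for $q\in Q$ and $f\in F$, are called \emph{used}. They must be pairwise distinct. We also require the following for all $n<N$, all points $m$ of $\ell_n$ and all $q\in Q$.
\begin{enumerate}
\item[(a)] $\psi_n[\varphi_n(m)]$ is the residue of $w(m)$ modulo $V_b$.
\item[(b)] $\{[z]:z\in Z_n\}=\ker\psi_n$.
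\item[(c)] $\psi[P_q]\equiv w(q)$.
\item[(d)] $P_q(c_n)\subseteq\varphi_n(m)$ if and only if $m$ lies on $q$.
\item[(e)] Writing $P_m=\gen{\varphi_n(m),\,t-c_n}$, the idealistic prime $(P_m,F)$ does not collapse.
\end{enumerate}
A \emph{refinement} is a partial specification obtained by enlarging $N$, $Q$ and $F$ and keeping the earlier data.
\end{definition}

Condition (e) says that, for $f\in F$, every maximal ideal containing $f(c_n)$ is in $Z_n$. The elements of $F$ will be inverted, and this will remove the sets $Z_n$. There is an empty specification, with $N=0$ and $Q=F=\emptyset$.

\begin{proposition}[Refinement]\label{propRef}
Each of the following can be achieved by refining a given partial specification.
\begin{enumerate}
\item $N$ increases by one.
\item A given ordinary curve belongs to $Q$.
\item A given horizontal prime is used.
\item For given $n<N$ and $z\in Z_n$, the idealistic prime $(\gen{z,t-c_n},F)$ collapses.
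\end{enumerate}
\end{proposition}

\begin{proof}
\emph{1.} By Lemma \ref{lemHilb}, choose a new $c_N$ such that the ideals $P(c_N)$, for $P$ used, are distinct and maximal. Let $Z_N$ consist of the ideals $f(c_N)D$ for $f\in F$, together with one maximal ideal from each class in $\ker\psi_N$, chosen different from all the $P_q(c_N)$. The ideals $f(c_N)D$ have class zero, so (b) holds.

Let $\theta$ be in the image of $\psi_N$. Consider the set of points of $\ell_N$ whose weight has residue $\theta$, and the set of $z\in\Max D\setminus Z_N$ with $\psi_N[z]=\theta$. The first is countably infinite by Definition \ref{defX}. So is the second, by Lemma \ref{lemHilb}, because $Z_N$ has finitely many elements in each class. Since $\psi$ is onto, these sets partition the points of $\ell_N$ and $\Max D\setminus Z_N$ respectively as $\theta$ varies.

Each $q\in Q$ has length $\le N$, so the divisors $q\cdot\ell_N$ are distinct single points. By (c) and \eqref{eqW},
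$$\rho_N\psi[P_q(c_N)]=\rho_N\psi[P_q]\equiv\rho_Nw(q)=w(q\cdot\ell_N).$$
We can therefore choose a bijection $\varphi_N$ from the points of $\ell_N$ onto $\Max D\setminus Z_N$ that satisfies (a) and sends $q\cdot\ell_N$ to $P_q(c_N)$ for every $q\in Q$. Then (d) and (e) hold for the new index.

\smallskip\noindent\emph{2.} Let $q\notin Q$. By item 1 we may assume that its length is $\le N$. Choose $\kappa$ with $\psi(\kappa)=w(q)$. For $n<N$, write $q\cdot\ell_n=\sum r_m\,m$. By (a) and \eqref{eqW}, the class $\kappa-\sum r_m[\varphi_n(m)]$ lies in $\ker\psi_n$. By (b) it is the class of some $z_n\in Z_n$. So the ideal
$$\mathfrak b_n=z_n\prod\nolimits_m\varphi_n(m)^{r_m}$$
has class $\kappa$. Lemma \ref{lemInt} gives an unused horizontal prime $P_q$ of class $\kappa$ with $P_q(c_n)=\mathfrak b_n$ for all $n<N$. It satisfies (c) and (d).

\smallskip\noindent\emph{3.} Let $P$ be horizontal and unused. For $n<N$ and $m$ on $\ell_n$, let $r_m$ be the exponent of $\varphi_n(m)$ in $P(c_n)$, and put $E_n=\sum r_m\,m$. The other prime factors of $P(c_n)$ are in $Z_n$. So (a) and (b) give
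$$w(E_n)\equiv\rho_n\psi[P].$$
By Lemma \ref{lemDens} there is $\gamma\in V_b$ such that $v=\psi[P]+\gamma$ satisfies $\deg v=1$ and $\rho_nv=w(E_n)$ for all $n<N$. Then $q=(v;E_0,\dots,E_{N-1};i)$ is an ordinary curve of $X_T$ of length $N$, and $q\notin Q$ for a suitable $i$. Add $q$ to $Q$ with $P_q=P$. Conditions (c) and (d) hold by construction.

\smallskip\noindent\emph{4.} By (b) there is $z'\in Z_n$ with $[z']=-[z]$. Apply Lemma \ref{lemInt} with $\kappa=0$, $\mathfrak b_n=zz'$, and $\mathfrak b_j=D$ for $j\ne n$. We get an unused horizontal prime $fA$ with $f(c_n)\in z$. Adding $f$ to $F$ preserves (e).
\end{proof}

\subsection{The localization}

\begin{theorem}\label{thBranch}
If $T$ has a branch, there is a multiplicative monoid $U\subseteq A$ such that $\Spec(U^{-1}A)\simeq X_T$.
\end{theorem}

\begin{proof}
There are countably many ordinary curves, horizontal primes and pairs $(n,z)\in\N\times\Max D$. Starting from the empty specification, Proposition \ref{propRef} gives a sequence of refinements with the following properties. The integer $N$ tends to infinity. Every ordinary curve enters $Q$. Every horizontal prime is eventually used. Every ideal $\gen{z,t-c_n}$ with $z\in Z_n$ eventually meets $F$.

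Put $P_0=0$ and $P_{\ell_n}=\gen{t-c_n}$. We now have a prime $P_x$ for each $x\in X_T$. These primes are distinct, $P_x$ has the same height as $x$, and by (d) the map $x\mapsto P_x$ is an order embedding.

Let $U$ be generated by all the sets $F$ and by the polynomials of $k[t]$ that vanish at no $c_n$. The primes $P_m$ avoid $U$ by (e). Every $P_x$ is contained in some $P_m$, so it avoids $U$ too.

Conversely, let $P\ne0$ be a prime that avoids $U$. If $P$ is horizontal, it is used and is not of the form $fA$ with $f\in F$, so it is some $P_q$. Otherwise $P$ contains a monic irreducible polynomial of $k[t]$, which must be some $t-c_n$. Then either $P=P_{\ell_n}$, or $P=\gen{z,t-c_n}$ with $z\in\Max D$. In the second case $z\notin Z_n$, so $P$ is some $P_m$.
\end{proof}

\section{Kaplansky's problem}\label{secKap}

\subsection{The general case}

\begin{theorem}\label{thMain}
For a tree $T$ the following properties are equivalent.
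\begin{itemize}
\item[$(a)$] $T$ has a branch.
\item[$(b)$] $X_T$ is isomorphic to the spectrum of a localization of $A$.
\item[$(c)$] $X_T$ is a Noetherian spectrum.
\end{itemize}
Consequently $\mathcal N_2$ is complete analytic. In particular it is neither Borel nor coanalytic.
\end{theorem}

\begin{proof}
Theorem \ref{thBranch} gives $(a)\Rightarrow(b)$, the implication $(b)\Rightarrow(c)$ is clear, and Theorem \ref{thWF} gives $(c)\Rightarrow(a)$. The last assertions follow from Corollary \ref{corAn}, Lemma \ref{lemCont} and Theorem \ref{thIF}.
\end{proof}

\begin{corollary}\label{corMain}
Let $\mathcal C$ be a coanalytic set of orders on $\N$. Suppose that it contains every order isomorphic to the spectrum of a two-dimensional regular excellent domain. Then $\mathcal C$ contains a surface that is not the spectrum of any Noetherian ring.
\end{corollary}

\begin{proof}
Localizations of $A$ are regular and excellent. So the coanalytic set $\{T:X_T\in\mathcal C\}$ contains all trees with a branch. By Theorem \ref{thIF} it also contains a well-founded tree. Apply Theorem \ref{thWF}.
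\end{proof}

\subsection{Surfaces with enough curves}

In $X_T$, a curve through a given point may be forced to meet given curves elsewhere. We now show that when this never happens, there is no obstruction.

\begin{definition}
A surface \emph{has enough curves} if, for each point $m$, each finite set $S$ of curves and each finite set $M$ of points, there is a curve $q\notin S$ through $m$ such that no point of $q$ other than $m$ belongs to $M$ or lies on a curve of $S$.
\end{definition}

This is a weak form of the main axiom for $\Spec\Z[t]$ in \cite{Wi}. It does not ask for curves through several given points.

\begin{theorem}\label{thPos}
A surface with enough curves is the spectrum of a Noetherian factorial domain.
\end{theorem}

\begin{proof}
We again refine partial specifications, but now the ring varies. A \emph{stage} consists of a finite subset $Y$ of the surface, a countable regular domain $B$ and an order embedding $y\mapsto P_y$ of $Y$ in $\Spec B$, subject to three conditions:
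\begin{itemize}
\item $Y$ contains $0$ and all common points of any two of its curves;
\item $P_y$ has the height that $y$ has in the surface;
\item every maximal ideal of $B$ is some $P_y$.
\end{itemize}
Such a ring is semilocal and regular, hence factorial, and $\dim B\le2$. A stage $(Y',B',P')$ \emph{extends} it if $Y\subseteq Y'$, $B\subseteq B'$, and $P'_y=P_yB'$ and $P'_y\cap B=P_y$ for $y\in Y$. We start with $Y=\{0\}$ and $B=\Q$.

We describe three extensions. In each we give a domain $C\supseteq B$ and primes $P'_y$ at which $C$ is regular. The ring $B'$ is the localization of $C$ at the complement of their union. Unless otherwise stated, $P'_y=P_yC$ for $y\in Y$.

\smallskip\noindent\emph{Adding a point $m\notin Y$.} It lies on at most one curve of $Y$. Take $C=B[u,u']$. Put $P'_m=P_pC+\gen u$ if $m$ lies on $p\in Y$, and $P'_m=\gen{u,u'}$ if there is no such $p$.

\smallskip\noindent\emph{Adding a curve $q\notin Y$.} First add the finitely many points where $q$ meets the curves of $Y$. Let $J=\gen{g_1,\dots,g_r}$ be the intersection of the $P_m$ for the points $m\in Y$ on $q$, with $J=B$ if there are none. Take $C=B[u_1,\dots,u_r]$ and $P'_q=\gen{\sum g_iu_i}$. This ideal is prime because the $g_i$ have no common factor. It is contained in $P_yC$ exactly when $J\subseteq P_y$, that is, when $y$ is a point of $q$.

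\smallskip\noindent\emph{Factoring a prime element $f$ of $B$ that generates no $P_p$.} Let $m_1,\dots,m_r$ be the points of $Y$ with $f\in P_{m_i}$. We have $r\ge1$ because $f$ is not a unit. Choose successively distinct curves $q_i\notin Y$ through $m_i$, such that no other point of $q_i$ belongs to $Y$, lies on a curve of $Y$, or lies on an earlier $q_j$. Put $Y'=Y\cup\{q_1,\dots,q_r\}$ and
$$C=B[u_1,\dots,u_r]/\gen{u_1\cdots u_r-f},\qquad P'_{q_i}=\gen{u_i},\qquad P'_{m_i}=P_{m_i}C+\gen{u_i}.$$
The $B$-module $C$ is free on the monomials not divisible by $u_1\cdots u_r$. So, for a prime $P\not\ni f$ of $B$, the ring $C/PC$ embeds in a Laurent polynomial ring over the fraction field of $B/P$, and $PC$ is prime. In particular $C$ is a domain. The quotients by $P'_{q_i}$ and $P'_{m_i}$ are polynomial rings in the $u_j$, $j\ne i$, over $B/fB$ and $B/P_{m_i}$. Thus all the $P'_y$ are prime, and $u_i$ belongs only to $P'_{q_i}$ and $P'_{m_i}$.

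Inverting the $u_j$ for $j\ne i$ turns $C$ into the Laurent polynomial ring $B[u_j^{\pm1}:j\ne i]$. There $P'_{q_i}$ and $P'_{m_i}$ become the extensions of $fB$ and $P_{m_i}$, and the primes $P_yC$ with $f\notin P_y$ survive. This gives regularity, the heights, the contractions and the inclusions. It also gives $P_{m_i}B'=P'_{m_i}B'$, since $P'_{m_i}B'$ is the only maximal ideal of $B'$ containing $P_{m_i}$. In $B'$ we have $f=u_1\cdots u_r$. A prime element of $B$ not associated to $f$ stays prime or becomes a unit.

\smallskip
Using these three operations, we build a sequence of stages in which the sets $Y$ exhaust the surface and every nonzero element eventually becomes a unit times a product of generators of ideals $P_p$, with $p$ a curve. Let $R$ be the union of the rings. The ideals $P_yR$ are finitely generated primes, ordered like the surface, and $R$ is factorial.

A nonzero prime $P$ of $R$ contains some $P_pR$ with $p$ a curve. If it is larger, it contains a second one, $P_qR$. At a stage containing $p$ and $q$, the prime $P\cap B$ then has height two, so it is some $P_m$. At all later stages $P_m$ generates a maximal ideal, whence $P=P_mR$. So the $P_yR$ are all the primes of $R$, and $R$ is Noetherian by Cohen's theorem.
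\end{proof}

\begin{corollary}\label{corPos}
For a surface in which every curve has finitely many points, the following properties are equivalent.
\begin{itemize}
\item[$(a)$] It is a Noetherian spectrum.
\item[$(b)$] For each point $m$ and each finite set $M$ of other points, infinitely many curves through $m$ avoid $M$.
\item[$(c)$] It is the spectrum of a Noetherian factorial domain.
\end{itemize}
\end{corollary}

\begin{proof}
For $(a)\Rightarrow(b)$ we may assume that the ring is a domain. Given finitely many curves, prime avoidance provides a nonzero $f\in P_m$ outside their primes and outside those of $M$. A minimal prime of $f$ inside $P_m$ gives a further curve through $m$ that avoids $M$. Since curves have finitely many points, $(b)$ implies that there are enough curves. So $(b)\Rightarrow(c)$ by Theorem \ref{thPos}. Finally $(c)\Rightarrow(a)$ is clear.
\end{proof}

\appendix
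\section{Annex: Borel, analytic and coanalytic conditions}

\subsection{Conditions on countable orders}

The orders on $\N$ form a closed subset of $\{0,1\}^{\N\times\N}$, hence a Polish space. Trees, and ring structures on $\N$, form Polish spaces in a similar way. A subset of a Polish space is \emph{analytic} if it is the projection of a Borel subset of a product with another Polish space. It is \emph{coanalytic} if its complement is analytic. Both classes contain the Borel sets and are closed under countable unions, countable intersections and continuous preimages \cite[Section 14]{Ke}.

Consider a condition built from the relation $\le$ with negations, countable conjunctions and disjunctions, and quantifiers over elements, finite subsets and integers. The orders on $\N$ that satisfy it form a Borel set. This covers statements about heights, saturated chains and minimal upper bounds, including those that use ``infinitely many'' or ``all but finitely many''. It covers every sentence of the logic $L_{\omega_1\omega}$.

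If we also allow an initial block of universal quantifiers over arbitrary subsets or sequences, as in a chain condition, we obtain a coanalytic set. Corollary \ref{corMain} therefore applies to any countable list of necessary conditions of these kinds.

\subsection{Trees}

An analytic set is \emph{complete} if every analytic subset of $\N^\N$ is its preimage under some continuous map. An analytic set that has a complete analytic set as a continuous preimage is itself complete.

\begin{theorem}[{\cite[Sections 26 and 27, Theorem 27.1]{Ke}}]\label{thIF}
The set of trees that have a branch is complete analytic. A complete analytic set is not coanalytic.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Cb} Claborn L. \emph{Every abelian group is a class group}. Pacific J. Math. 18 (1966), 219--222.

\bibitem{Ck} Clark P. L. \emph{Elliptic Dedekind domains revisited}. Enseign. Math. 55 (2009), 213--225.

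\bibitem{CoL} Colbert C., Loepp S. \emph{Every finite poset is isomorphic to a saturated subset of the spectrum of a Noetherian UFD}. J. Algebra 643 (2024).

\bibitem{CL} Coquand T., Lombardi H. \emph{Constructions cach\'ees en alg\`ebre abstraite. Dimension de Krull, Going Up, Going Down}. arXiv:1712.04728.

\bibitem{DL} de Souza Doering A. M., Lequain Y. \emph{The gluing of maximal ideals. Spectrum of a Noetherian ring. Going up and going down in polynomial rings}. Trans. Amer. Math. Soc. 260 (1980), 583--593.

\bibitem{FRW} Foreman M., Rudolph D., Weiss B. \emph{The conjugacy problem in ergodic theory}. Ann. of Math. 173 (2011), 1529--1586.

\bibitem{FJ} Fried M., Jarden M. \emph{Field Arithmetic}. Third edition, Springer, 2008.

\bibitem{HW} Heinzer W., Wiegand S. \emph{Prime ideals in two-dimensional polynomial rings}. Proc. Amer. Math. Soc. 107 (1989), 577--586.

\bibitem{He} Heitmann R. \emph{Examples of noncatenary rings}. Trans. Amer. Math. Soc. 247 (1979), 125--136.

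\bibitem{Ho} Hochster M. \emph{Prime ideal structure in commutative rings}. Trans. Amer. Math. Soc. 142 (1969), 43--60.

\bibitem{Ke} Kechris A. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{Mc} McAdam S. \emph{Saturated chains in Noetherian rings}. Indiana Univ. Math. J. 23 (1974), 719--728.

\bibitem{MT} Mellor T., Tressl M. \emph{Non-axiomatizability of real spectra in $\mathcal L_{\infty\lambda}$}. Ann. Fac. Sci. Toulouse Math. 21 (2012), 343--358.

\bibitem{Ro} Rosen M. \emph{Elliptic curves and Dedekind domains}. Proc. Amer. Math. Soc. 57 (1976), 197--201.

\bibitem{We} Wehrung F. \emph{Spectral spaces of countable Abelian lattice-ordered groups}. Trans. Amer. Math. Soc. 371 (2019), 2133--2158.

\bibitem{Wi} Wiegand R. \emph{The prime spectrum of a two-dimensional affine domain}. J. Pure Appl. Algebra 40 (1986), 209--214.

\bibitem{WW} Wiegand R., Wiegand S. \emph{Prime ideals in Noetherian rings: a survey}. In: Ring and Module Theory, Birkh\"auser, 2010, 175--193.

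\end{thebibliography}
\end{document}
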